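# Quantitative stochastic homogenization without strict convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an algebraic rate of homogenization for every convex integral functional with $p$-growth, $1\le p<\infty$, and finite range of dependence, in dimension $d\ge2$. No strict convexity or smoothness is assumed, and systems are allowed. We also prove the large-scale Lipschitz estimate for the degenerate and singular $p$-Laplacian with random coefficients. For scalar problems with $p\neq d$, the homogenization length is polynomial in the contrast. For $p=1$ we obtain a rate of convergence to the surface tension of random minimal surfaces.

## 1. Introduction

### 1.1 Setting

Fix $d\ge2$, $m\ge1$, $p\in[1,\infty)$ and $\Lambda\ge1$. Let $f:\mathbb R^d\times\mathbb R^{m\times d}\to\mathbb R$ be a random Carathéodory function, convex in its second variable, with
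$$|\xi|^p\le f(x,\xi)\le\Lambda(1+|\xi|^p).\tag{1.1}$$
Let $\mathcal F(A)$ be the $\sigma$-algebra generated by the integrals of $f(\cdot,\xi)$ over bounded Borel subsets of $A$. We assume throughout:

* the law of $f$ is invariant under $\mathbb Z^d$-translations;
* $\mathcal F(A)$ and $\mathcal F(B)$ are independent whenever $\operatorname{dist}(A,B)\ge1$.

Deterministic periodic integrands are included. Write $(w)_Q$ for the mean of $w$ over $Q$, and $\square_n=(0,n)^d$. Set
$$\nu(Q,\xi)=\inf_{\varphi\in W_0^{1,p}(Q)}\big(f(\cdot,\xi+\nabla\varphi)\big)_Q,\qquad \bar f_n(\xi)=\mathbb E\,\nu(\square_n,\xi).$$
Along dyadic $n$, the $\bar f_n$ decrease to the homogenized integrand $\bar f$. All these functions are convex in $\xi$ and satisfy (1.1). Put
$$E_\varepsilon(u,V)=\int_Vf(x/\varepsilon,\nabla u),\qquad \bar E(u,V)=\int_V\bar f(\nabla u).$$

Some statements also use the following condition, for $p>1$ and some $q\ge\max(2,p)$:
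$$\frac{f(x,\xi)+f(x,\xi')}2-f\Big(x,\frac{\xi+\xi'}2\Big)\ge\frac1\Lambda\,\frac{|\xi-\xi'|^q}{(1+|\xi|+|\xi'|)^{q-p}}.\tag{UC}$$
For every $1<p<\infty$, it holds for the $p$-Laplacian $(\xi\cdot A(x)\xi)^{p/2}$ with uniformly elliptic $A$, and for the orthotropic integrand $\sum_ia_i(x)|\xi_i|^p$.

### 1.2 Previous results

Qualitative homogenization is due to Dal Maso and Modica [DM] for $p>1$; see [AML] for $p=1$.

Armstrong and Smart [AS] proved an algebraic rate and a large-scale Lipschitz estimate when $p=2$ and $D^2_\xi f$ is bounded above and below. They suggested that other growth exponents should be accessible, but noted that "some form of strict convexity is essential to our method". The uniformly elliptic theory was developed further in [AM, AFK]. Fischer and Neukamm [FN] obtained optimal rates under a spectral gap assumption.

For $p>2$, Clozeau and Gloria [CG] obtained optimal rates for the *non-degenerate* operator $A(x)(1+|\xi|^{p-2})\xi$ with smooth coefficients built from a Gaussian field. They require $p<2(d-1)/(d-3)$ if $d\ge4$, and describe the degeneracy of the $p$-Laplacian as out of reach. For *periodic* equations of $p$-Laplace type, Koch and Schäffner [KS] proved uniform gradient bounds with every finite integrability exponent, and Lipschitz bounds in the non-degenerate case.

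For linear equations, Armstrong, Kuusi and Loher [AKL] proved that the homogenization length is polynomial in the contrast, improving on [AK].

For random minimal surfaces there are bounds on the fluctuations around the mean [BR, DG]. For planar lattice models, Alexander's method [Al] also controls the mean. I know of no previous rate for the mean when $d\ge3$.

### 1.3 New results

**Theorem 1 (cell formula).** There are $\alpha>0$ and $C$, depending only on $d,m,p,\Lambda$, such that for all dyadic $N$ and all $\xi$,
$$0\le\bar f_N(\xi)-\bar f(\xi)\le C(1+|\xi|^p)N^{-\alpha}.$$

For a bounded Lipschitz domain $U$, let $I_\varepsilon(g)$ and $\bar I(g)$ be the infima of $E_\varepsilon(\cdot,U)$ and $\bar E(\cdot,U)$ over $g+W_0^{1,p}(U)$.

**Theorem 2 (Dirichlet problem).** Let $t\in(p,\infty)$. If $p>1$, let $s\in(0,d)$ be arbitrary. If $p=1$, let $s>0$ be sufficiently small. There are $\alpha>0$ and $C$, depending only on $d,m,p,\Lambda,t,s,U$ (and $q$ in (iii)), with the following property.

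For each $\varepsilon\in(0,1]$ and $M\ge1$, outside an event of probability at most $C\exp(-\varepsilon^{-s})$, the following hold for all $g\in W^{1,t}(U)$ with $\|\nabla g\|_{L^t(U)}\le M$.

(i) $|I_\varepsilon(g)-\bar I(g)|\le CM^p\varepsilon^\alpha$.

(ii) For every $u\in g+W^{1,p}_0(U)$ with $E_\varepsilon(u,U)\le I_\varepsilon(g)+\varepsilon^d$, there is $w\in g+W_0^{1,p}(U)$ with
$$\|u-w\|_{L^p(U)}\le CM\varepsilon^\alpha,\qquad\bar E(w,U)\le\bar I(g)+CM^p\varepsilon^\alpha .$$

(iii) Under (UC), the minimizers of the two problems satisfy $\|u^\varepsilon-\bar u\|_{L^p(U)}\le CM\varepsilon^\alpha$.

Without strict convexity minimizers need not be unique, so (ii) is the natural substitute for (iii). The range $s<d$ is the same as in [AS], and $s>d$ is impossible.

**Theorem 3 (large-scale Lipschitz estimate).** Let $m=1$, $p>1$, $s\in(0,d)$, and assume (UC). There is $C=C(d,p,q,\Lambda,s)$ and, for each $M\ge1$, a random variable $\mathcal X_M$ with $\mathbb P(\mathcal X_M>r)\le C\exp(-r^s)$, such that the following holds. If $u$ is a local minimizer of $E_1$ in $B_R$ and $(|\nabla u|^p)_{B_R}\le M^p$, then
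$$(|\nabla u|^p)_{B_r}\le CM^p\qquad\text{for all }\mathcal X_M\le r\le R.$$

For $p$-homogeneous $f$, such as the $p$-Laplacian, normalizing $u$ gives $(|\nabla u|^p)_{B_r}\le C(|\nabla u|^p)_{B_R}$ for $\mathcal X_1\le r\le R$. For periodic $f$ we have $\mathcal X_M\le C$. Thus, in the variational setting, the theorem also covers the degenerate periodic case excluded from the Lipschitz estimate of [KS].

**Theorem 4 (high contrast).** Let $m=1$ and $p\ne d$. Then Theorems 1 and 2 hold with some $\alpha,s>0$ depending only on $d,p,t$ (and $q$ in (iii)), and with $C\le C_0\Lambda^{C_0}$, where $C_0$ is independent of $\Lambda$.

This is a nonlinear counterpart of the polynomial bound in [AKL]. It does not contain their theorem, which also covers $p=d=2$ and nonsymmetric or degenerate coefficients.

Finally, let $m=p=1$ and let $f$ be positively one-homogeneous, for example $a(x)|\xi|$. For a unit vector $e$, set
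$$\mathcal A_R(e)=\inf\big\{E_1(u,B_R):u\in W^{1,1}(B_R),\ u=\mathbf 1_{\{x\cdot e>0\}}\text{ on }\partial B_R\big\}.$$
This is the coarea formulation of the least weighted area of a surface spanning an equator of $B_R$. Let $\omega_{d-1}$ be the volume of the unit ball of $\mathbb R^{d-1}$.

**Corollary 5 (surface tension).** There are $\alpha(d)>0$ and $C(d,\Lambda)$ such that, for $R\ge1$,
$$\mathbb P\Big(\sup_e\Big|\frac{\mathcal A_R(e)}{\omega_{d-1}R^{d-1}}-\bar f(e)\Big|>CR^{-\alpha}\Big)\le C\exp(-R^\alpha).$$

The exponents $\alpha$ are not claimed to be optimal, and I do not know whether (UC) can be removed from Theorem 3. Two other restrictions are necessary. Theorem 3 fails for systems even with constant coefficients [SY]. Theorem 1 fails for $d=p=1$, where $\nu(\square_N,1)$ can be the minimum of $N$ independent variables and converge arbitrarily slowly.

### 1.4 The method

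For convex periodic problems, one averages a competitor over its integer translates; see [Mü]. This flattens it without raising its energy. In a random medium the translates are adapted to the wrong environment, and the argument fails.

We repair it by sorting competitors into a small number of classes according to their macroscopic profile. The least energy in a class concentrates strongly enough to allow a union bound over all classes and all translations. So if a profile is realized at some energy, each of its translates is realized at almost the same energy *in the same environment*. These realizations can then be averaged.

The other tools are Widman's hole filling, De Giorgi's slicing and Talagrand's inequality [Ta]. Non-concentration of energy has been used before to obtain concentration of measure, for example in [GNO, CJQ]. Playing entropy against concentration is familiar from first-passage percolation [Al].

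Theorem 3 follows the philosophy of Avellaneda and Lin [AL]. Their scheme needs $C^{1,\alpha}$ regularity for the homogenized problem, which is not known here. We use instead a Lipschitz estimate with leading constant one (Lemma 5.1), which can be iterated without loss.

## 2. Two preliminary estimates

**Conventions.** Constants $C,c$ depend only on the parameters in the relevant statement. We may assume that $\varepsilon$ is small and $N$ is large. Convexity and (1.1) give
$$|f(x,\xi)-f(x,\xi')|\le C(1+|\xi|+|\xi'|)^{p-1}|\xi-\xi'|,\tag{2.1}$$
and likewise for $\nu(Q,\cdot)$, $\bar f_n$ and $\bar f$. Hence, on bounded domains, all our energies are Lipschitz functions of the gradient on bounded subsets of $L^p$. Infima over deterministic sets of functions are measurable by separability.

For $M\ge1$, the integrand $M^{-p}f(x,M\xi)$ satisfies the same hypotheses as $f$, including (UC) when assumed. It therefore suffices to treat $M=1$ and $|\xi|\le1$.

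Fix a smooth even probability density $\eta$ supported in $B_1$. Write $u_\delta=u*\eta_\delta$ and $V^\delta=\{x:\operatorname{dist}(x,V)<\delta\}$. We use
$$\|u_\delta-u\|_p\le\delta\|\nabla u\|_p,\qquad\|\nabla^2u_\delta\|_p\le C\delta^{-1}\|\nabla u\|_p,\qquad\bar E(u_\delta,V)\le\bar E(u,V^\delta).$$

After subtracting a constant, we extend boundary data $g$ to $\mathbb R^d$ with support in a fixed ball and $\|g\|_{W^{1,t}}\le C$. Elements of $g+W^{1,p}_0(U)$ are extended by $g$. With $\gamma=1-p/t$, Hölder's inequality gives
$$\int_A(1+|\nabla g|^p)\le C|A|^\gamma\qquad\text{if }|A|\le C.\tag{2.2}$$
A *near-minimizer* is a function $u$ as in Theorem 2(ii).

### 2.1 Energy does not concentrate

For $K\ge1$ and $\kappa\in(0,1]$, let $\mathcal D_\varepsilon(V;K,\kappa)$ be the deterministic set of $u\in W^{1,p}(\mathbb R^d;\mathbb R^m)$ such that
$$\|u\|_{W^{1,p}(\mathbb R^d)}\le K,\qquad\sup_x\int_{V\cap B_{\sqrt\varepsilon}(x)}|\nabla u|^p\le K\varepsilon^\kappa .$$

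**Lemma 2.1.**

(a) There are $K,\kappa$ such that every near-minimizer belongs to $\mathcal D_\varepsilon(\mathbb R^d;K,\kappa)$.

(b) If $m=1$ and $p\ne d$, one may take $\kappa=\kappa(d,p,t)$ and $K\le C_0\Lambda^{C_0}$.

(c) There is $\kappa_0\in(0,1]$ such that every local minimizer of $E_\varepsilon$ in $B_\rho(x)$, $\rho\le1$, satisfies
$$\int_{B_r(x)}|\nabla u|^p\le C(r/\rho)^{\kappa_0}\Big(1+\int_{B_\rho(x)}|\nabla u|^p\Big)\qquad(r\le\rho).$$

*Proof.* (a) Put $\varphi=u-g$. Comparison with $g$ gives $\|\varphi\|_{W^{1,p}}\le C$. All balls below are centred at $x$. Let $H(r)=\int_{B_r}|\nabla\varphi|^p$, let $\varepsilon\le r\le r_0(U)$, and put $A=B_{4r}\setminus \bar B_r$. This annulus is connected because $d\ge2$.

If $B_{2r}\subset U$, put $k=(\varphi)_A$. Otherwise put $k=0$; in that case the exterior cone condition gives $|A\setminus U|\ge cr^d$. In both cases Poincaré's inequality gives $\int_A|\varphi-k|^p\le Cr^p\int_A|\nabla\varphi|^p$.

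Compare $u$ with $u-\chi(\varphi-k)$, where $\chi$ is a cutoff between $B_r$ and $B_{2r}$. By (1.1) and (2.2),
$$H(r)\le C\big(H(4r)-H(r)\big)+Cr^{d\gamma}.$$
Thus $H(r)\le\theta H(4r)+Cr^{d\gamma}$ with $\theta<1$. Iteration gives $H(r)\le Cr^{2\kappa}$ for some $\kappa>0$. Take $r=\sqrt\varepsilon$ and use (2.2).

(c) Use the same argument with $g=0$ and interior balls only.

(b) Let $T$ be truncation at the levels $\pm h$. Let $\chi$ be a cutoff between $B_\lambda$ and $B_{2\lambda}$, where $\varepsilon\le\lambda\le1$. Let $k\in\mathbb R$, and assume that $k=0$ or $B_{2\lambda}\subset U$. Put $A=\{|\varphi-k|<h\}$. The admissible function $u-\chi T(\varphi-k)$ has gradient
$$(1-\chi\mathbf 1_A)\nabla u+\chi\mathbf 1_A\nabla g-T(\varphi-k)\nabla\chi.$$
The last term has $L^p$ norm at most $Ch\lambda^{d/p-1}$. Whenever this is bounded, convexity, (2.1) and near-minimality give
$$\int_{B_\lambda\cap A}|\nabla u|^p\le C\big(\lambda^{d\gamma}+h\lambda^{d/p-1}\big).\tag{2.3}$$

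Let $r=\sqrt\varepsilon$. If $p<d$, take $k=0$, $\lambda=r$ and $h=r^{-(d/p-1)/2}$. The complement of $A$ is handled by comparing $u$ with $g+T(\varphi)$:
$$\int_{\{|\varphi|\ge h\}}|\nabla u|^p\le C|\{|\varphi|\ge h\}|^\gamma+\varepsilon^d\le Ch^{-p\gamma}+\varepsilon^d.$$

If $p>d$, then $[\varphi]_{C^{0,\beta}}\le C$ with $\beta=1-d/p$. When $B_{2\sqrt r}\subset U$, take $(k,\lambda,h)=(\varphi(x),r^{1/2},Cr^\beta)$. Otherwise $\varphi$ vanishes somewhere in $B_{2\sqrt r}$, and we take $(k,\lambda,h)=(0,r^{1/4},Cr^{\beta/2})$. In both cases $B_r\subset B_\lambda\cap A$, and (2.3) applies.

Each case bounds $\int_{B_r}|\nabla u|^p$ by a power of $r$ depending only on $d,p,t$, times a constant polynomial in $\Lambda$. ∎

### 2.2 Constrained minima concentrate

Talagrand's inequality [Ta, Theorem 4.1.1] states that, on a product probability space,
$$\mathbb P(A)\,\mathbb P\big(d_T(\cdot,A)\ge\lambda\big)\le e^{-\lambda^2/4},\qquad d_T(\omega,A)=\sup_{c_i\ge0,\ \sum c_i^2\le1}\ \inf_{\omega'\in A}\sum_ic_i\mathbf 1_{\{\omega_i\ne\omega_i'\}}.$$

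**Lemma 2.2.** Let $W$ be a Borel subset of a fixed ball, and let $\mathcal C\subset\mathcal D_\varepsilon(W;K,\kappa)$ be nonempty and deterministic. Put $G_{\mathcal C}=\inf_{u\in\mathcal C}E_\varepsilon(u,W)$. There is a deterministic $e_{\mathcal C}\ge0$ such that
$$\mathbb P\big(|G_{\mathcal C}-e_{\mathcal C}|>C\varepsilon^{\kappa/4}\big)\le8\varepsilon^{-1/2}\exp(-\varepsilon^{-\kappa/2}).$$
The constant $C$ does not depend on $\mathcal C$.

*Proof.* Let $b=\lceil\varepsilon^{-1/2}\rceil$. For $0\le j<b$, define the corridors
$$S_j=\{x:\ x_i/\varepsilon\in[j,j+1]+b\mathbb Z\text{ for some }i\}.$$
Then $\sum_j\mathbf 1_{S_j}\le d$ almost everywhere. Put $\rho_u=\Lambda(1+|\nabla u|^p)$. The deterministic sets
$$\mathcal C_j=\Big\{u\in\mathcal C:\int_{W\cap S_j}\rho_u\le\frac db\int_W\rho_u\Big\}$$
therefore cover $\mathcal C$. Discard the empty ones and put $G_j=\inf_{u\in\mathcal C_j}E_\varepsilon(u,W\setminus S_j)$. Then
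$$0\le G_{\mathcal C}-\min_jG_j\le C\sqrt\varepsilon.$$

Fix $j$. The components $P_i$ of $\mathbb R^d\setminus S_j$ are cubes of side at most $\sqrt\varepsilon$, at mutual distance at least $\varepsilon$. The restrictions of $f(\cdot/\varepsilon,\cdot)$ to them are independent. For $u\in\mathcal C_j$, the numbers $c_i(u)=\int_{W\cap P_i}\rho_u$ satisfy
$$\sum_ic_i(u)^2\le\max_ic_i(u)\sum_ic_i(u)\le C\varepsilon^\kappa.$$

Suppose first that $\mathcal C_j$ is finite. Take as independent coordinates
$$\omega_i=\big(E_\varepsilon(u,W\cap P_i)\big)_{u\in\mathcal C_j}\in\prod_{u\in\mathcal C_j}[0,c_i(u)],$$
so that $G_j(\omega)=\min_u\sum_i\omega_i(u)$. If $G_j(\omega)<y$ with minimizer $u$, and $G_j(\omega')\ge y+\lambda$, then $\lambda\le\sum_ic_i(u)\mathbf 1_{\{\omega_i\ne\omega_i'\}}$. Talagrand's inequality with $A=\{G_j\ge y+\lambda\}$ gives
$$\mathbb P(G_j<y)\,\mathbb P(G_j\ge y+\lambda)\le\exp\big(-\lambda^2/(C\varepsilon^\kappa)\big).$$
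This extends to general $\mathcal C_j$ by exhausting a countable dense subset.

Consequently $G_j$ differs from a median $e_j$ by more than $C\varepsilon^{\kappa/4}$ with probability at most $4\exp(-\varepsilon^{-\kappa/2})$. Set $e_{\mathcal C}=\min_je_j$ and sum over $j$. ∎

## 3. Averaging translates in a random medium

**Proposition 3.1.** Let $V\subset B_{R_0}$ be a deterministic Borel set, $K\ge1$ and $\kappa\in(0,1]$. Let
$$0<a\le\frac{\kappa}{28(d+1)},\qquad\delta=\varepsilon^a,$$
and let $n$ be dyadic with $\ell:=\varepsilon n\in(\delta^4/2,\delta^4]$. For small $\varepsilon$, outside an event of probability at most $\exp(-\varepsilon^{-\kappa/4})$, every $u\in\mathcal D_\varepsilon(V^{3\delta};K,\kappa)$ satisfies
$$\bar E(u_\delta,V)\le\int_V\bar f_n(\nabla u_\delta)\le E_\varepsilon(u,V^{3\delta})+C\delta.\tag{3.1}$$
The constant depends on $V$ only through $R_0$.

*Proof.* The first inequality is $\bar f\le\bar f_n$. Write $W=V^{3\delta}$ and $\tau=\delta^7\ge\varepsilon$.

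*Step 1: classes of profiles.* Averaging over grid cubes of side $c\tau$ changes an element of $\mathcal D_\varepsilon(W;K,\kappa)$ by at most $K\tau/4$ in $L^p$. On $W$, the averaged functions lie in a ball of radius $K$ in a space of dimension at most $C_0\tau^{-d}$. Cover this ball by balls of radius $K\tau/4$. We obtain a deterministic partition of $\mathcal D_\varepsilon(W;K,\kappa)$ into classes $\mathcal C$ of $L^p(W)$-diameter at most $K\tau$. The number of classes is at most
$$\exp(C_0\tau^{-d-1})\le\exp(C_0\varepsilon^{-\kappa/4}),$$
where $C_0$ is independent of $K$ and $\Lambda$.

For $z\in Z:=\varepsilon\mathbb Z^d\cap B_{2\delta}$, put
$$G^z_{\mathcal C}=\inf_{u\in\mathcal C}E_\varepsilon\big(u(\cdot-z),W+z\big).$$
By stationarity, this has the law of $G_{\mathcal C}$. Let $\mathcal G$ be the event that $|G^z_{\mathcal C}-e_{\mathcal C}|\le C\delta$ for all classes $\mathcal C$ and all $z\in Z$. Since $\varepsilon^{\kappa/4}\le\delta$, Lemma 2.2 and a union bound give
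$$\mathbb P(\mathcal G^c)\le\exp(-\varepsilon^{-\kappa/4})\le\delta.$$

*Step 2: averaging.* Fix a class $\mathcal C$ and a deterministic $w\in\mathcal C$. On $\mathcal G$, choose for each $z\in Z$ a function $u^z\in\mathcal C$ with $E_\varepsilon(u^z(\cdot-z),W+z)\le e_{\mathcal C}+C\delta$. Define
$$v=\sum_{z\in Z}\lambda_z\,u^z(\cdot-z),\qquad\lambda_z=\int_{z+[0,\varepsilon)^d}\eta_\delta.$$
The weights sum to one, and $V^\delta\subset W+z$ for every $z\in Z$. By convexity,
$$E_\varepsilon(v,V^\delta)\le e_{\mathcal C}+C\delta,\qquad\|\nabla v\|_p\le K.\tag{3.2}$$
Replacing each $u^z$ by $w$ changes $v$ by at most $K\tau$ in $L^p(V^\delta)$. Replacing the resulting sum by the convolution $w_\delta$ costs at most $\sqrt d\,K\varepsilon$. Hence
$$\|v-w_\delta\|_{L^p(V^\delta)}\le C\delta^7.\tag{3.3}$$

*Step 3: cutting into cells.* Let $Q$ range over the cubes of the grid $\ell\mathbb Z^d+(0,\ell)^d$ that meet $V$. They lie in $V^\delta$. Let $A_Q$ be the affine function with the same mean and the same mean gradient $\xi_Q$ as $w_\delta$ on $Q$. The slopes $\xi_Q$ are deterministic, and $\sum_Q|Q||\xi_Q|^p\le K^p$. Poincaré's inequality and (3.3) give
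$$\sum_Q\int_Q|\nabla w_\delta-\xi_Q|^p\le C(\ell/\delta)^p,\qquad\sum_Q\int_Q|v-A_Q|^p\le C(\delta^7+\ell^2/\delta)^p\le C\delta^{7p}.\tag{3.4}$$

In each $Q$, consider $\lceil1/\delta\rceil$ consecutive layers of thickness $\delta^2\ell$, starting at $\partial Q$. One of them carries at most a fraction $\delta$ of $\int_Q|\nabla v|^p$. Let $\chi$ increase from $0$ to $1$ as one crosses this layer inwards. Testing with $A_Q+\chi(v-A_Q)$ gives
$$|Q|\,\nu(Q/\varepsilon,\xi_Q)\le E_\varepsilon(v,Q)+C\delta\int_Q(1+|\xi_Q|^p+|\nabla v|^p)+\frac{C}{(\delta^2\ell)^p}\int_Q|v-A_Q|^p.$$
Sum over $Q$, using (3.2), (3.4) and $\delta^2\ell\ge\delta^6/2$. We find
$$\sum_Q|Q|\,\nu(Q/\varepsilon,\xi_Q)\le e_{\mathcal C}+C\delta\qquad\text{on }\mathcal G.$$

*Step 4: taking expectations.* The left side is always at most $C$, and each $Q/\varepsilon$ is an integer translate of $\square_n$. We obtain the deterministic inequality
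$$\sum_Q|Q|\,\bar f_n(\xi_Q)\le e_{\mathcal C}+C\delta.$$
Every $u\in\mathcal C$ satisfies $\|\nabla u_\delta-\nabla w_\delta\|_{L^p(V)}\le C\tau/\delta$. Together with (2.1), (3.4) and $\bar f_n\ge0$, this gives
$$\int_V\bar f_n(\nabla u_\delta)\le e_{\mathcal C}+C\delta.$$
Finally, on $\mathcal G$ we have $e_{\mathcal C}\le G^0_{\mathcal C}+C\delta\le E_\varepsilon(u,W)+C\delta$. ∎

**Proof of Theorem 1.** Let $|\xi|\le1$, $U=(0,1)^d$ and $\varepsilon=1/N$. Take $g$ smooth and equal to $\xi x$ on $(-2,3)^d$, and let $u$ be a near-minimizer. By Lemma 2.1(a), we may apply Proposition 3.1 with $V=U^\delta$.

The mean of $\nabla u_\delta$ over $V$ is $\xi$, and $|V|\ge1$. Outside the exceptional event, Jensen's inequality gives
$$\bar f_n(\xi)\le\int_V\bar f_n(\nabla u_\delta)\le E_\varepsilon(u,U^{4\delta})+C\delta\le\nu(\square_N,\xi)+C\delta.$$
Take expectations. Since $n\le N/2$,
$$\bar f_{N/2}(\xi)\le\bar f_n(\xi)\le\bar f_N(\xi)+CN^{-a}.$$
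Summing over dyadic scales proves the theorem with $\alpha=\kappa/(28(d+1))$. ∎

## 4. The Dirichlet problem

### 4.1 Stochastic integrability

We first strengthen the probability bound by subadditivity, as in [AS].

**Lemma 4.1.** For each $s\in(0,d)$ there is $\beta>0$ with the following property. For dyadic $N$ and $M\ge1$, outside an event of probability at most $C\exp(-N^s)$,
$$\nu(\square_N,\xi)\le\bar f(\xi)+CM^pN^{-\beta}\qquad\text{for all }|\xi|\le M.\tag{4.1}$$
If $p>1$, then outside such an event we also have
$$\big(f(\cdot,\nabla v)\big)_{\square_N}\ge\bar f\big((\nabla v)_{\square_N}\big)-CM^pN^{-\beta}\tag{4.2}$$
for all $v\in W^{1,p}(\square_N)$ with $|(\nabla v)_{\square_N}|\le M$.

*Proof.* Take $M=1$. Let $n$ be the largest dyadic integer not exceeding $N^{(d-s)/(2d+4)}$. By subadditivity, $\nu(\square_N,\xi)$ is at most the average of $\nu(\cdot,\xi)$ over the subcubes of side $n$. These bounded variables split into $2^d$ families of independent ones.

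By Hoeffding's inequality and Theorem 1, where $\alpha\le1$, the average exceeds $\bar f(\xi)+Cn^{-\alpha}$ with probability at most
$$2^d\exp\big(-n^{-2\alpha}(N/n)^d\big)\le2^d\exp(-N^{(d+s)/2}).$$
A union bound over a $1/N$-net of the unit ball, together with (2.1), gives (4.1).

Now let $p>1$, and define
$$\mu(Q,\sigma)=\min_{v\in W^{1,p}(Q)}\big(f(\cdot,\nabla v)-\sigma\cdot\nabla v\big)_Q.$$
For $|\sigma|\le C$, this quantity is bounded and Lipschitz in $\sigma$. Moreover $|Q|\mu(Q,\sigma)$ is superadditive. Let $\bar f^*$ be the convex conjugate of $\bar f$. We claim that
$$\mathbb E\,\mu(\square_n,\sigma)\ge-\bar f^*(\sigma)-Cn^{-c}.\tag{4.3}$$

Rescale to $U=(0,1)^d$ with $\varepsilon=1/n$. Let $u$ be a minimizer with mean zero, extended so that $\|u\|_{W^{1,p}(\mathbb R^d)}\le C$. It is a local minimizer of $E_\varepsilon$ in $U$. Put $\kappa=\kappa_0/4$, take $\delta$ as in Proposition 3.1, and let $V=\{x\in U:\operatorname{dist}(x,\partial U)>5\delta\}$.

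Since $\delta\ge\varepsilon^{1/4}$, Lemma 2.1(c) with $\rho=\delta$ shows that $u\in\mathcal D_\varepsilon(V^{3\delta};C,\kappa)$. Outside the exceptional event of Proposition 3.1,
$$E_\varepsilon(u,U)\ge\bar E(u_\delta,V)-C\delta\ge\sigma\cdot\int_V\nabla u_\delta-|V|\bar f^*(\sigma)-C\delta.$$
Hölder's inequality on the boundary strip gives $|\int_V\nabla u_\delta-\int_U\nabla u|\le C\delta^{1-1/p}$. Taking expectations proves (4.3).

The same Hoeffding and net argument now shows that, with the required probability, $\mu(\square_N,\sigma)\ge-\bar f^*(\sigma)-CN^{-\beta}$ for all $|\sigma|\le C$. Choosing $\sigma\in\partial\bar f((\nabla v)_{\square_N})$ gives (4.2). ∎

### 4.2 Restoring the boundary values

**Lemma 4.2.** Let $u\in g+W_0^{1,p}(U)$ with $\|\nabla u\|_p\le C$. For small $\delta$, put $S=\{x\in U:\operatorname{dist}(x,\partial U)\le3\delta\}$. There is $w\in g+W_0^{1,p}(U)$ such that
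$$\|w-u\|_{L^p(U)}\le C\delta,\qquad\bar E(w,U)\le\bar E(u_\delta,U^\delta)+C\delta^\gamma,\qquad\int_S(1+|\nabla w|^p)\le C\delta^\gamma.$$
Moreover, $\nabla^2w$ has $L^p$ norm at most $C/\delta$ on $\{x\in U:\operatorname{dist}(x,\partial U)>\delta\}$.

*Proof.* There is $Y\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ such that, for small $\delta$, the diffeomorphism $T(x)=x+\delta Y(x)$ maps $S$ outside $U^\delta$. To construct $Y$, patch the outward vertical directions of the Lipschitz charts with a partition of unity, and multiply by a large constant.

Put $z=u_\delta\circ T$ and $\chi=\min(1,\operatorname{dist}(\cdot,\partial U)/\delta)$. Define $w=g+\chi(z-g)$ in $U$.

On $S$ we have $z=g_\delta\circ T$. Hence $\|z-g\|_{L^t(S)}\le C\delta$ and $\|\nabla w\|_{L^t(S)}\le C$. Since $|S|\le C\delta$, this gives the bound on $S$. The bounds on $w-u$ and $\nabla^2w$ follow using $\|z-u\|_p\le C\delta$ and $\|\nabla^2z\|_p\le C/\delta$.

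Since $\nabla T=\mathrm{Id}+O(\delta)$, a change of variables and (2.1) give $\bar E(z,U)\le\bar E(u_\delta,U^{C\delta})+C\delta$. On $U^{C\delta}\setminus U^\delta$ we have $\nabla u_\delta=\nabla g_\delta$, so this set contributes at most $C\delta^\gamma$. ∎

### 4.3 Proof of Theorem 2

Take $M=1$ and $\delta=\varepsilon^a$, with $a>0$ small. Choose a dyadic $N$ with $\ell=\varepsilon N\in(\delta^2/2,\delta^2]$. Let $Q$ range over the cubes of the $\ell$-grid in a fixed neighbourhood of $U$. A function with $\|\nabla u\|_p\le C$ has $|(\nabla u)_Q|\le M':=C\ell^{-d/p}$.

Apply Lemma 4.1 to every $Q/\varepsilon$, with $M'$ and some $s'\in(s,d)$. Choose $a$ so small that
$$a(2d+2\beta+1)\le\beta,\qquad(1-2a)s'>s.$$
Then the errors in (4.1) and (4.2) are at most $C\delta$, and the total exceptional probability is at most $C\exp(-\varepsilon^{-s})$. We work outside this event.

*Upper bound.* Choose $v\in g+W_0^{1,p}(U)$ with $\bar E(v,U)\le\bar I(g)+\delta$, and let $w$ be obtained from $v$ by Lemma 4.2. Then
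$$\bar E(w,U)\le\bar E(v,U^{2\delta})+C\delta^\gamma\le\bar I(g)+C\delta^\gamma.$$
For each $Q$ meeting $U\setminus S$, put $\xi_Q=(\nabla w)_Q$. By (4.1), there is $\varphi_Q\in W_0^{1,p}(Q)$ with
$$\int_Qf(x/\varepsilon,\xi_Q+\nabla\varphi_Q)\le|Q|\big(\bar f(\xi_Q)+C\delta\big).$$
Poincaré's inequality gives $\sum_Q\int_Q|\nabla w-\xi_Q|^p\le C(\ell/\delta)^p\le C\delta^p$. Using (2.1) twice, and the bound on $S$,
$$I_\varepsilon(g)\le E_\varepsilon\Big(w+\sum_Q\varphi_Q,U\Big)\le\sum_Q|Q|\bar f(\xi_Q)+C\delta^\gamma\le\bar I(g)+C\delta^\gamma.\tag{4.4}$$

*Lower bound.* We claim that every near-minimizer $u$ satisfies
$$\bar E(u_\delta,U^\delta)\le E_\varepsilon(u,U^{4\delta})+C\delta.\tag{4.5}$$
For every $p\ge1$ and small $a$, this follows from Lemma 2.1(a) and Proposition 3.1, after removing a further event of probability $\exp(-\varepsilon^{-\kappa/4})$. This suffices when $p=1$.

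For $p>1$, no further event is needed. Let $\Pi$ denote averaging on the grid cubes. Jensen's inequality and (4.2) give
$$\int_{U^\delta}\bar f\big((\Pi\nabla u)*\eta_\delta\big)\le\int_{U^{2\delta}}\bar f(\Pi\nabla u)\le E_\varepsilon(u,U^{3\delta})+C\delta.$$
Since $\nabla u-\Pi\nabla u$ has mean zero on each cube, $\|(\nabla u-\Pi\nabla u)*\eta_\delta\|_p\le C\ell/\delta\le C\delta$. This proves (4.5).

Let $w$ now be obtained from $u$ by Lemma 4.2. By (4.5), (2.2) and (4.4),
$$\bar I(g)\le\bar E(w,U)\le I_\varepsilon(g)+C\delta^\gamma\le\bar I(g)+C\delta^\gamma.$$
This proves (i) and (ii).

*Proof of (iii).* For vector fields $A,B$ and $\Theta=1+|A|+|B|$, Hölder's inequality gives
$$\int|A-B|^q\,\Theta^{p-q}\ge\|A-B\|_p^q\,\|\Theta\|_p^{p-q}.\tag{4.6}$$
Apply (UC) and (4.6), with normalized measure, to the optimal gradients for $\nu(Q,\xi)$ and $\nu(Q,\xi')$. Here $\|A-B\|_p\ge|\xi-\xi'|$ and $\|\Theta\|_p\le C(1+|\xi|+|\xi'|)$. Thus $\nu(Q,\cdot)$, and hence $\bar f$, satisfies (UC) with $C$ in place of $\Lambda$.

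Now apply (UC) for $\bar f$ and (4.6) to $\nabla w$ and $\nabla\bar u$. Since $\bar E(\frac{w+\bar u}2,U)\ge\bar I(g)$, we get $\|\nabla w-\nabla\bar u\|_p^q\le C\delta^\gamma$. Poincaré's inequality and (ii) finish the proof. ∎

**Proof of Theorem 4.** Repeat the proofs with Lemma 2.1(b) in place of (a). Use only (4.1) from Lemma 4.1, and derive (4.5) from Proposition 3.1, so that $s=\kappa/4$.

Hole filling is then never used, and it was the only source of exponents depending on $\Lambda$. The smallness conditions on $\varepsilon$ involve only the exponents, the dimension and $U$. Every constant comes from a bounded number of applications of (1.1), (2.1), (UC) and inequalities independent of $\Lambda$. Each is therefore bounded by a polynomial in $K$ and $\Lambda$, and $K\le C_0\Lambda^{C_0}$. ∎

**Proof of Corollary 5.** Rescale to $U=B_1$, with $\varepsilon=1/R$. For $M\ge2$, let $g_M=\min(1,(Mx\cdot e)_+)$. Its trace is within $C/M$ of $\mathbf 1_{\{x\cdot e>0\}}$ in $L^1(\partial B_1)$.

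By Gagliardo's theorem, each $h\in L^1(\partial B_1)$ is the trace of a function whose $W^{1,1}$ norm is at most $C\|h\|_{L^1}$. With (2.1), this gives $|R^{1-d}\mathcal A_R(e)-I_\varepsilon(g_M)|\le C/M$.

Since $\bar f$ is one-homogeneous and $\nabla g_M$ is a nonnegative multiple of $e$, Jensen's inequality gives
$$\bar I(g_M)=\bar f\Big(\int_{B_1}\nabla g_M\Big)=\omega_{d-1}\bar f(e)+O(1/M).$$
Theorem 4 bounds $|I_\varepsilon(g_M)-\bar I(g_M)|$ by $CM\varepsilon^\alpha$, simultaneously for all $e$. Take $M=\varepsilon^{-\alpha/2}$ and decrease $\alpha$. ∎

## 5. The Lipschitz estimate

In this section $m=1$, $p>1$, and (UC) holds.

We use the Caccioppoli, higher integrability and De Giorgi estimates [Gi, Chapters 6–7] in the following form. There are $t>p$ and $\gamma_0\in(0,1)$, depending only on $d,p,\Lambda$, such that every local minimizer $v$ in $B_{2\rho}$ of a functional obeying (1.1) satisfies
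$$(|\nabla v|^t)_{B_\rho}^{1/t}+\rho^{\gamma_0-1}[v]_{C^{0,\gamma_0}(B_\rho)}\le C\Big(1+\rho^{-1}\inf_{k\in\mathbb R}(|v-k|^p)^{1/p}_{B_{2\rho}}\Big).\tag{5.1}$$

Define the Lipschitz constant at step $h$ by
$$\operatorname{Lip}_h(v;r)=\sup\big\{|v(x+y)-v(x)|/h:\ x\in B_r,\ |y|=h\big\}.$$
Since $d\ge2$, two points at distance at most $h$ are both at distance exactly $h$ from some third point. Chaining along a segment therefore gives
$$|v(x)-v(x')|\le\operatorname{Lip}_h(v;r)\,(|x-x'|+2h)\qquad(x,x'\in B_r).\tag{5.2}$$

### 5.1 An estimate with leading constant one

**Lemma 5.1.** There are $h_0,c>0$ and $C$ with the following property. If $v$ is a local minimizer of $\bar E$ in $B_{1/2}$, $h\le h_0$ and $L=\operatorname{Lip}_h(v;1/5)$, then
$$\|\nabla v\|_{L^\infty(B_{1/6})}\le L+C(1+L)h^c.$$

*Proof.* We show that, for $r\in[1/6,1/5]$ and $L=\operatorname{Lip}_h(v;r)$,
$$\operatorname{Lip}_{h/2}(v;r-\sqrt h)\le L+C(1+L)h^c.\tag{5.3}$$
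The lemma follows by iterating over the steps $2^{-i}h$. The total loss of radius is less than $4\sqrt h$, and the factors $1+C(2^{-i}h)^c$ multiplying $1+L$ have product at most $1+Ch^c$.

Dividing $v$ by $1+L$ and rescaling $\bar f$ as in Section 2, we may assume $L\le1$. Fix $y$ with $|y|=h/2$, and put
$$w=v(\cdot+y)-v,\qquad A=\nabla v,\qquad B=\nabla v(\cdot+y),\qquad\Theta=1+|A|+|B|.$$
Let $J=4d+1$, $b=q(1+d/\gamma_0)$ and $\tau=h^{1/(4b)}$. For $0\le j\le J$, set
$$k_j=\tfrac12Lh+j\tau h,\qquad\rho_j=r-\tfrac{j+1}{J+1}\sqrt h.$$
By (5.1) and (5.2), on every ball $B'$ of radius $\sqrt d\,h$ centred in $B_{\rho_0}$,
$$|w|\le3h,\qquad[w]_{C^{0,\gamma_0}(B')}\le Ch^{1-\gamma_0},\qquad\int_{B'}\Theta^p\le Ch^d.\tag{5.4}$$

Let $n_j$ be the number of cubes of the $h$-grid containing a point of $B_{\rho_j}$ at which $w>k_j$. We show that these numbers decay rapidly. Fix $j<J$ and put $\psi=(w-k_j)_+$. Choose a cutoff $\zeta$ supported in $B_{\rho_j}$, equal to one on $B_{\rho_{j+1}+h}$, with $|\nabla\zeta|\le Ch^{-1/2}$.

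*An upper bound.* Both $v$ and $v(\cdot+y)$ are local minimizers. Compare them with $v+\frac12\zeta\psi$ and $v(\cdot+y)-\frac12\zeta\psi$, respectively. On $\{\psi>0\}$ we have $\nabla\psi=B-A$, and the new gradients are
$$(1-\zeta)A+\zeta\tfrac{A+B}2+\tfrac12\psi\nabla\zeta,\qquad(1-\zeta)B+\zeta\tfrac{A+B}2-\tfrac12\psi\nabla\zeta.$$
Elsewhere the gradients are unchanged almost everywhere. Also $|\psi\nabla\zeta|\le C\sqrt h$. Add the two minimality inequalities. Convexity, (UC), (2.1) and (5.4) give
$$\int\zeta|\nabla\psi|^q\Theta^{p-q}\le C\sqrt h\int_{B_{\rho_j}\cap\{\psi>0\}}\Theta^{p-1}\le C\sqrt h\,h^dn_j.\tag{5.5}$$

*A lower bound.* For $x\in B_r$,
$$w(x)+w(x+y)=v(x+2y)-v(x)\le Lh\le2k_j.$$
Thus $\psi(x)>0$ forces $\psi(x+y)=0$. Consequently
$$\psi(x)\le|\psi(x+y)-\psi(x)|.\tag{5.6}$$

Suppose $x_0\in B_{\rho_{j+1}}$ and $w(x_0)>k_{j+1}$. By (5.4), we have $\psi\ge\tau h/2$ on a ball about $x_0$ of radius $c\tau^{1/\gamma_0}h\le h/2$. Integrating (5.6) over this ball gives
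$$(|\nabla\psi|)_{B_h(x_0)}\ge c\tau^{1+d/\gamma_0}.$$
By (4.6) and (5.4),
$$\int_{B_h(x_0)}|\nabla\psi|^q\Theta^{p-q}\ge c\tau^bh^d=ch^{1/4}h^d.$$

Choose one such point $x_0$ in each cube counted by $n_{j+1}$. The balls $B_h(x_0)$ have bounded overlap, and $\zeta=1$ on them. Comparison with (5.5) yields
$$n_{j+1}\le Ch^{1/4}n_j.$$
Since $n_0\le Ch^{-d}$, we obtain $n_J\le Ch^{1/4}<1$ if $h_0$ is small. Hence $w\le\frac h2(L+2J\tau)$ on $B_{r-\sqrt h}$.

The same argument applies to $-v$, with the integrand $\bar f(-\,\cdot)$. Since $y$ was arbitrary, (5.3) follows. ∎

### 5.2 Proof of Theorem 3

Take $M=1$. Let $K\ge1$ be a constant to be chosen; the constants $C$ in (5.7)–(5.9) do not depend on it.

Call a power $r$ of $8$ *good* if the exceptional event of Theorem 2 does not occur for the following data: $\varepsilon=1/r$, $U=B_{1/2}$, the exponent $t$ of (5.1), a fixed $s'\in(s,d)$, and the gradient bound $C_1K$. Here $C_1$ is a sufficiently large constant determined by (5.1).

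*One step.* Suppose $r\le R/2$ is large and good, and $\operatorname{osc}_{B_r}u\le Kr$. Put $\tilde u(x)=u(rx)/r$. By (5.1), $\|\nabla\tilde u\|_{L^t(B_{1/2})}\le C_1K$.

Let $v$ minimize $\bar E$ in $B_{1/2}$ with boundary values $\tilde u$. Theorem 2(iii) gives $\|\tilde u-v\|_{L^p(B_{1/2})}\le CKr^{-\alpha}$. By (5.1), both functions have Hölder seminorm at most $CK$ on $B_{1/4}$. Interpolation gives
$$\|\tilde u-v\|_{L^\infty(B_{1/4})}\le CKr^{-2\beta},\tag{5.7}$$
for some $\beta\in(0,1)$ independent of $K$.

Define $L(r)=\operatorname{Lip}_{r^{1-\beta}}(u;r)$. With $h=r^{-\beta}$, (5.7) implies
$$\operatorname{Lip}_h(v;1/5)\le L(r)+CKr^{-\beta},\qquad L(r/8)\le\|\nabla v\|_{L^\infty(B_{1/6})}+CKr^{-\beta}.$$
Lemma 5.1 with this step $h$ therefore gives
$$L(r/8)\le L(r)+C\big(K+L(r)\big)r^{-c}.\tag{5.8}$$
Using Lemma 5.1 with the fixed step $h_0\le1/20$ instead gives
$$L(r/8)\le C\big(1+r^{-1}\operatorname{osc}_{B_r}u\big)+CKr^{-\beta}.\tag{5.9}$$

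*Iteration.* Let $r_0$ be the largest power of $8$ not exceeding $R/2$. By (5.1) and Poincaré's inequality, $\operatorname{osc}_{B_{r_0}}u\le C_2r_0$. With $C\ge1$ the constant in (5.9), set
$$L_0=C(1+C_2)+1,\qquad K=4(L_0+1).$$
Choose a deterministic $r_*$ so large that the step above applies for $r\ge r_*$, that $CKr_*^{-\beta}\le1$, and that $\sum_{8^i\ge r_*}2CK8^{-ci}\le1$.

Let $\mathcal X$ be the smallest power of $8$, at least $r_*$, such that every power $r\ge\mathcal X$ is good. Theorem 2 and a union bound give $\mathbb P(\mathcal X>\rho)\le C\exp(-\rho^s)$.

If $r_0\ge\mathcal X$, then (5.9) gives $L(r_0/8)\le L_0$. Whenever $L(r)\le L_0+1$, (5.2) gives $\operatorname{osc}_{B_r}u\le Kr$. So (5.8) applies at that scale if $r\ge\mathcal X$. By induction,
$$L(r)\le L_0+1\qquad\text{for all powers $r$ of $8$ in }[\mathcal X,r_0/8].$$
For these $r$, (5.1) yields $(|\nabla u|^p)_{B_{r/2}}\le C$.

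Finally let $\rho\in[\mathcal X,R]$, and choose a power $r$ of $8$ with $2\rho\le r<16\rho$. If $r\le r_0/8$, the last estimate bounds $(|\nabla u|^p)_{B_\rho}$. Otherwise $\rho\ge cR$, and the bound follows directly from the hypothesis on $B_R$. ∎
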